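# *Local Entropy and Its Strict Increase in a Hamiltonian Chain.*

Claude

*Autonomous unpublished manuscript*

A chain of anharmonic oscillators, started from a quasi-local distribution, is considered over times proportional to the number of particles. A local entropy and its flux are constructed from Hamilton's equations and are shown to obey an exact conservation law. The flux equals the heat flux divided by the temperature, with an error bounded explicitly by the deviation from local equilibrium. This law is applied to the contact of two subsystems whose temperatures, pressures or velocities differ slightly. Let hydrodynamics predict a shock of strength $\alpha$. For almost all states of a wide class of chains, the Boltzmann entropy of the fields averaged along the rays $x/t=\mathrm{const}$ is proved to grow at a rate of at least $\alpha^5/C$. The bound is uniform in the size of the cells, and it fails only with exponentially small probability. No noise, ergodic hypothesis or low-density limit is used.

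Sharov /1/ proposed to describe each part of a nonequilibrium system by a canonical distribution with its own temperature, and to give it an entropy which changes through exchange of heat. He expected that the sum of these entropies can grow, and that the contact of subsystems with different temperatures or momenta gives a nonzero effect on time average. He left both points open. His formulas also presuppose that the distribution keeps its quasi-local form.

Liouville's theorem shows that the entropy does not fall below its initial value /2/, and that it is monotone if the macroscopic evolution is autonomous /3/. Neither argument excludes a constant entropy. With added noise, Euler's equations have been derived while the flow is smooth, and so produces no entropy /4, 5/. A Clausius inequality covering shocks has been obtained for a chain with heat baths /6/. Actual growth is known in the Boltzmann–Grad limit /7/ and in solvable systems such as the ideal gas /8/. For nonintegrable chains and gases, shocks and their entropy have been studied by simulation and by assuming hydrodynamics /9–11/. I know of no earlier proof of extensive growth for a given anharmonic chain without noise.

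Below, the entropy balance is derived without assuming local equilibrium (Theorem 1), and strict growth is deduced from it (Theorem 2).

## Mechanics and quasi-local ensembles.

Let the potential $V\ge0$ be of class $C^2$, with $0\le V''\le K$ and $V(r)/|r|\to\infty$ as $|r|\to\infty$. Then $V'^2\le2KV$. The stretches $r_i$ and momenta $p_i$, $-N<i\le N$, obey

$$\dot r_i=p_i-p_{i-1},\qquad \dot p_i=\pi_i-\pi_{i+1},\qquad \pi_i=-V'(r_i).\tag{1}$$

At the ends, the velocity $p_{-N}=u_L$ and the pressure $\pi_{N+1}=P_R$ are fixed. The flow preserves phase volume. The microstate is denoted by $X$. Put

$$e_i=\tfrac12p_i^2+V(r_i),\qquad w_i=(r_i,p_i,e_i),\qquad f_i=(-p_{i-1},\,\pi_i,\,p_{i-1}\pi_i),$$

so that $\dot w_i=f_i-f_{i+1}$.

An equilibrium state with temperature $\Theta=1/\beta$, pressure $P$ and velocity $u$ is labelled by $\lambda=\beta(P,-u,1)$. Its one-particle density is $\exp(-k_\lambda)$, where $k_\lambda(w)=\lambda\cdot w+\psi(\lambda)$ and $\psi$ normalizes. With $\Phi(\lambda)=\beta Pu$, the mean densities and currents are

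$$U_\lambda=-\nabla\psi,\qquad F_\lambda=(-u,P,Pu)=-\nabla\Phi .$$

We write $q_\lambda(F)=\lambda\cdot(F-F_\lambda)=\lambda\cdot F+\Phi(\lambda)$. Direct substitution gives

$$q_\lambda(f_i)=\beta\,(p_{i-1}-u)(\pi_i-P).\tag{2}$$

The equilibrium entropy of $U=(\tau,u,e)$ is $s(U)=\inf_\lambda k_\lambda(U)$. The following facts on exponential families are standard. The map $\lambda\mapsto U_\lambda$ is an analytic diffeomorphism of the half-space $\beta>0$ onto the set $e>u^2/2+V(\tau)$. Its inverse is written $\lambda(U)$. On this set $s$ is strictly concave and increases with $e$, and elsewhere $s=-\infty$. The one-particle relative entropy

$$D(\lambda'|\lambda)=k_\lambda(U_{\lambda'})-s(U_{\lambda'})$$

is comparable to $|\lambda-\lambda'|^2$ on compact sets, and it has compact sublevel sets in $\lambda'$.

Fix a state $\lambda_L$ with velocity $u_L$. A *pattern* is a piecewise continuous function $\lambda(x)$ on $[-1,1]$, with values in a compact set, equal to $\lambda_L$ near $-1$. Its quasi-local distribution is

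$$\nu_{\lambda(\cdot)}=\exp\Big(-\sum_i k_{\lambda(i/N)}(w_i)\Big).$$

This is the counterpart for the chain of the distribution in /1/. Fix an initial pattern $\lambda^0(x)$. A sequence of initial ensembles is *admissible* if its densities are at most $\exp(o(N))\,\nu_{\lambda^0}$.

By (2), $\sum_ik_\lambda(w_i)$ is conserved for $\lambda=(P_R,-u_L,1)$. Hence at all times

$$\sum_i(|w_i|+|f_i|)\le C\Big(N+\sum_ie_i(0)\Big).\tag{3}$$

Under $\nu_{\lambda^0}$ the $e_i$ are independent and have exponential moments. Thus the right side has $L^2$ norm at most $CN$ in an admissible ensemble.

We pass to a subsequence along which the measures

$$\frac1N\sum_i\langle w_i(Nt)\rangle\delta_{i/N},\qquad \frac1N\sum_i\langle f_i(Nt)\rangle\delta_{i/N}$$

converge weakly on $(-1,1)$ to $U$ and $F$. The first converges for every $t$, being equicontinuous in $t$ against smooth test functions. The second converges after integration in $t$. We have $\partial_tU+\partial_xF=0$, and Cramér's bound gives $U(0)=U_{\lambda^0(x)}$.

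Since $|r|+|p|=o(e)$ at infinity, only the energy component of $U$ can have a singular part $e_{\rm sing}\ge0$. The symbol $s(U)$ will refer to the density of the absolutely continuous part.

## Local entropy

We now show that each part of the chain can be given an entropy with an exact balance equation.

**Theorem 1.** *For any admissible ensembles there are, along a further subsequence, measures $\sigma$ and $J$ on $\{t\ge0,\ |x|<1\}$, with $\sigma(t)$ weakly continuous in $t$, such that*

$$\partial_t\sigma+\partial_xJ=0,\qquad \sigma(0)=s(U(0)),\tag{4}$$

*and, for every equilibrium state $\lambda$,*

$$|J-q_\lambda(F)|\le v\,\eta_\lambda,\qquad \eta_\lambda:=k_\lambda(U)-\sigma,\qquad v=4\sqrt K.\tag{5}$$

The starting idea is the monotonicity of relative entropy under inclusion of light cones. It was used for quantum entanglement in /12/ and for relativistic fluids in /13/. Conservation of the total specific entropy in anharmonic systems is treated in /14/.

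A classical chain has no sharp light cone, and an arbitrarily small influence of the environment can change a Gibbs entropy greatly. We therefore minimize the relative entropy over small errors, with a tolerance that varies exponentially along the chain.

Let $Y$ be a random microstate coupled with $X(Nt)$, and put

$$d_i=\max\big(\sqrt K\,\|r_i^Y-r_i\|_{L^2},\ \|p_i^Y-p_i\|_{L^2}\big).$$

Call $Y$ *$b$-close* to $X(Nt)$ if $d_i\le\exp(i-Nb)$ for all $i$. By (3), at sites $i\le Nb'$ with fixed $b'<b$, the means of $w_i$ and $f_i$ for $Y$ and $X$ then differ by exponentially small amounts. Denoting relative entropy by $S(\cdot|\cdot)$, define

$$E^N_{\lambda(\cdot)}(t,b)=\frac1N\inf\{S(Y|\nu_{\lambda(\cdot)}):\ Y\text{ is }b\text{-close to }X(Nt)\}.\tag{6}$$

This function is nonnegative and nondecreasing in $b$. It is bounded, as the choice $Y=X(Nt)$, inequality (3) and Liouville's theorem show.

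Consider first its dependence on time. Let the pattern be smooth and equal to a constant $\lambda$ for $x\ge x_0$. Take $Y$ which is $b$-close at time $Nt_0$, with $b<1$. Evolve it by (1), forward or backward, with $P_R$ replaced by the pressure $P$ of $\lambda$.

We use a propagation estimate of the usual kind /15/. For $\Delta=\max_i\exp(-i)d_i$, equations (1) give, after a time of length $\theta$,

$$\Delta(\theta)\le\Delta(0)+\theta\exp(-N)|P-P_R|+3.8\sqrt K\int_0^\theta\Delta .$$

For large $N$, Gronwall's inequality yields $\Delta(\theta)\le\exp(-Nb+v\theta)$. So $Y$ is $(b-v|t_1-t_0|)$-close at time $Nt_1$.

The Gibbs entropy of $Y$ does not change. Writing $\lambda_i=\lambda(i/N)$, summing by parts and using (2) at both ends, we find

$$\frac d{d\theta}\sum_ik_{\lambda_i}(w_i^Y)=\sum_i(\lambda_i-\lambda_{i-1})\cdot f^Y_i+\Phi(\lambda)-\Phi(\lambda_L).$$

If $b-v|t_1-t_0|>x_0$, the means of the currents in this sum may be replaced by those for $X$. Therefore

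$$E^N_{\lambda(\cdot)}(t_1,b-v|t_1-t_0|)\le E^N_{\lambda(\cdot)}(t_0,b)+\int_{t_0}^{t_1}\omega\,dt+o(1),\tag{7}$$

$$\omega=\int\lambda'(x)\cdot F\,dx+\Phi(\lambda)-\Phi(\lambda_L).$$

For the constant pattern $\lambda_L$, the last two terms of (7) and the restriction involving $x_0$ are absent. The functions $E^N_{\lambda_L}(t,\cdot)$ are thus uniformly Lipschitz in $t$ with values in $L^1_{\rm loc}$. By Helly's theorem, a subsequence converges for every $t$ to a function $E(t,\cdot)$ at its points of continuity.

Consider next the dependence on the pattern. Let $b<b_1<b_2$, and let $Y$ be $b_2$-close. Replace its particles with $i>Nb_1$ by an independent sample from another pattern $\tilde\lambda$. By (3), the new microstate $\tilde Y$ is $b$-close for large $N$. Relative entropy decreases on taking marginals, so

$$S(\tilde Y|\nu_{\tilde\lambda})\le S(Y|\nu_\lambda)+\sum_{i\le Nb_1}\big\langle(k_{\tilde\lambda_i}-k_{\lambda_i})(w_i^Y)\big\rangle .$$

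Apply this in both directions, let $N\to\infty$, and then let $b_2-b\to0$. For every pattern whose jumps avoid the atoms of $U(t)$, and for all but countably many $b$, the function (6) converges to

$$E_{\lambda(\cdot)}(t,b)=E(t,b)+\int_{-1}^b(k_{\lambda(x)}-k_{\lambda_L})(U(t))\,dx.\tag{8}$$

Now define

$$\sigma=k_{\lambda_L}(U)-\partial_xE,\qquad J=q_{\lambda_L}(F)+\partial_tE .$$

The conservation law in (4) follows from that for $U$. By (8), $\partial_xE_{\lambda(\cdot)}=\eta_{\lambda(x)}$. At $t=0$ the choice $Y=X$ gives $E_{\lambda^0}=0$, which proves the initial condition in (4).

Finally, (7), used for both signs of $t_1-t_0$, gives

$$|\partial_tE_{\lambda(\cdot)}-\omega|\le v\,\partial_xE_{\lambda(\cdot)}$$

in distributions on $x>x_0$. In that region, by (8),

$$\partial_tE_{\lambda(\cdot)}-\omega=\partial_tE-(\lambda-\lambda_L)\cdot F-\Phi(\lambda)+\Phi(\lambda_L)=J-q_\lambda(F).$$

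Since $x_0>-1$ and $\lambda$ are arbitrary, (5) follows. It also shows that $J$ is a measure. Theorem 1 is proved.

## On the heat and the flux of entropy.

All the measures $\eta_\lambda$ are nonnegative. Taking the infimum over $\lambda$, we see that $h=s(U)-\sigma$ is a nonnegative measure, and

$$\eta_\lambda=h+D(\lambda(U)|\lambda)+\beta e_{\rm sing}.\tag{9}$$

Thus $h$ measures the deviation from local equilibrium. Choose $\lambda=\lambda(U)$ in (5), and let $Q=F_3-uF_2$ be the heat flux. For the densities we obtain, almost everywhere,

$$|J-Q/\Theta|\le v\,h.\tag{10}$$

This is Clausius's relation with an explicit error, valid arbitrarily far from equilibrium.

Two elementary facts will be used repeatedly. First, let $\varphi(\lambda)$ have bounded second derivatives near $\lambda'$, and let $h\le1$. Taylor's formula at a distance of order $\sqrt h$ shows that

$$|\varphi(\lambda)|\le C(h+|\lambda-\lambda'|^2)\quad\text{implies}\quad|\varphi(\lambda')|+|\nabla\varphi(\lambda')|^2\le C'h.\tag{11}$$

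Second, the positivity of $\eta_\lambda$ for all $\lambda$ near $\lambda'$ bounds $|U|$ by $C(1+\eta_{\lambda'})$. Hence, for $\lambda,\lambda'$ in a compact set,

$$\eta_\lambda\le C(1+\eta_{\lambda'}).\tag{12}$$

Applying (11) to (5) gives $|F-F_{\lambda(U)}|^2\le Ch$ when $h\le1$ and $\lambda(U)$ lies in a compact set. In a region where $h$ and $e_{\rm sing}$ vanish, Euler's equations therefore hold weakly and $J=0$.

We also have $\partial_t\eta_\lambda+\partial_x(q_\lambda(F)-J)=0$. By (5), the mass of $\eta_\lambda$ in an interval whose ends move inward with speed $v$ cannot increase. We call this the *cone property*.

## Contact of two subsystems.

Let $W(\tau,s)$ be the internal energy per particle, and let $c=\sqrt{W_{\tau\tau}}$ be the speed of sound. A shift of $r$ preserves entropy, which gives $c^2\le K$. In particular $c<v$.

Call a state $\lambda^\circ$ *regular* if $W_{\tau\tau\tau}\ne0$ there and no other state $\lambda$ satisfies

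$$F_\lambda-F_{\lambda^\circ}=c\,(U_\lambda-U_{\lambda^\circ}),\qquad s(U_\lambda)=s(U_{\lambda^\circ}).\tag{13}$$

Here and below $c$ and $W_{\tau\tau\tau}$ are taken at $\lambda^\circ$. This excludes an entropy-conserving jump moving exactly with the speed of sound. The analogous jumps at zero temperature are studied in /16/.

*If $V$ is not quadratic, almost every state is regular.* Indeed, $W$ is analytic and tends to $V(\tau)$ as $s\to-\infty$, so $W_{\tau\tau\tau}\ne0$ almost everywhere. At fixed $s$ put

$$Z(\tau^\circ,\tau)=W(\tau)-W(\tau^\circ)-W_\tau(\tau^\circ)(\tau-\tau^\circ)-\tfrac12W_{\tau\tau}(\tau^\circ)(\tau-\tau^\circ)^2 .$$

Eliminating $u$ from (13) gives $Z=\partial_\tau Z=0$ with $\tau\ne\tau^\circ$. At such a point $\partial_{\tau^\circ}Z=-\frac12W_{\tau\tau\tau}(\tau-\tau^\circ)^2\ne0$. So $Z=0$ locally defines $\tau^\circ$ as a function of $\tau$, and the exceptional $\tau^\circ$ are its critical values. They form a null set by Sard's theorem.

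Now let $\lambda^0=\lambda_L$ for $x\le0$ and $\lambda^0=\lambda_R$ for $x>0$, with both states within a distance $\varepsilon$ of $\lambda^\circ$. Put

$$\alpha=|P_L-P_R|-\operatorname{sgn}(W_{\tau\tau\tau})\,c\,(u_L-u_R).$$

Up to $O(\varepsilon^2)$, the condition $\alpha>0$ says that the solution of Euler's equations contains a shock /17/.

Fix any times $0<T_1<T_2<1/(4v)$, and divide $[-2v,2v]$ into finitely many intervals $I$. For a single trajectory, take the mean of $w_i(Nt)$ over the particles with $i/(Nt)\in I$. Average it over $t\in[T_1,T_2]$, and call the result $U_I^N$. Then

$$\Pi_N=\sum_I|I|\,s(U^N_I)-2v\,(s_L+s_R)$$

is the gain of Boltzmann entropy per unit of microscopic time. Here $s_L,s_R$ are the entropies of the two initial states. Finally, set

$$c_\infty=\limsup_{|r|\to\infty}\frac{|V'(r)|}{\sqrt{2V(r)}} .$$

**Theorem 2.** *Let $\lambda^\circ$ be regular and let $X(0)$ have distribution $\nu_{\lambda^0}$. There is a constant $C$, depending only on $V,\lambda^\circ,T_1,T_2$, such that the following holds whenever $0<\varepsilon\le1/C$ and $\alpha\ge C\varepsilon^2$.*

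*(a) If $c>c_\infty$, then for every partition*

$$\Pi_N\ge\alpha^5/C,$$

*except on a set of initial microstates whose probability decays exponentially in $N$.*

*(b) Whatever $c_\infty$ may be, let $\hat\lambda(\xi)$ be a continuous function with values in a compact set $\mathcal K$, equal to $\lambda_L$ for $\xi\le-2v$. Then, with $C$ depending also on $\mathcal K$,*

$$\liminf_{N\to\infty}\frac1N\int_{T_1}^{T_2}S\big(X(Nt)\,\big|\,\nu_{\hat\lambda(\cdot/t)}\big)\,dt\ge\alpha^5/C .$$

For many potentials the condition $c>c_\infty$ holds in every state. One has $c_\infty=0$ for a convex Fermi–Pasta–Ulam potential continued with growth $|r|^{3/2}$ outside an arbitrarily long interval. Another example is $V=r^2/2+\ln(1+\exp r)$, for which $c_\infty=1$. There the Brascamp–Lieb inequality $\operatorname{Var}r\le\Theta\langle1/V''\rangle$ /18/ gives $c^2\ge\Theta/\operatorname{Var}r>1$.

The theorem covers a temperature step in a chain at rest with uniform mean spacing, provided $W_{\tau s}\ne0$. Then $\alpha$ is comparable to $|\Theta_L-\Theta_R|$. This proviso also holds almost everywhere for nonquadratic $V$. Otherwise analyticity gives $W=V(\tau)+B(s)$, and

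$$\int\exp\big(-\beta[V(r)-V(\tau)-V'(\tau)(r-\tau)]\big)\,dr$$

does not depend on $\tau$. Letting $\beta\to\infty$ then shows that $V''$ is constant.

The next two sections prove Theorem 2.

## Averaging along rays.

Take any limit given by Theorem 1 for the step $\lambda^0$. A bar will denote the average over $t\in[T_1,T_2]$ along the ray $x=\xi t$. Integrals in $\xi$ are over $[-2v,2v]$.

By the cone property, for $v<|\xi|<3v$ and $t<1/(4v)$ all fields and currents are those of $\lambda_L$ or $\lambda_R$, and $J=0$. Together with (4), this property also gives

$$\int\bar\sigma\,d\xi=2v(s_L+s_R),\qquad \int\bar\eta_\lambda\,d\xi\le C(\varepsilon^2+|\lambda-\lambda^\circ|^2)\tag{14}$$

for $\lambda$ near $\lambda^\circ$. From now on we put

$$h=s(\bar U)-\bar\sigma\ \text{ in case (a)},\qquad h=\bar\eta_{\hat\lambda(\xi)}\ \text{ in case (b)}.$$

We are going to prove that

$$H:=\int h\,d\xi\ge\alpha^5/C.\tag{15}$$

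Let us check that this suffices. By (6) and (8), the lower limit of $N^{-1}S(X(Nt)|\nu_{\hat\lambda(\cdot/t)})$ is at least $\int\eta_{\hat\lambda(x/t)}\,dx$. So (b) follows from (15) by Fatou's lemma.

For (a), suppose that the event $\Pi_N<\alpha^5/(2C)$ has probability $\exp(-o(N))$ along a subsequence. By (3), the vector $(U^N_I)$ is bounded outside an event of exponentially small probability. Cover its bounded range by polynomially many cubes of side $1/N$. Condition on the supposed event together with its most probable cube.

The resulting ensembles are admissible, and along a subsequence $(U^N_I)$ converges in them to a constant vector $(U_I)$. Each $U_I$ is the mean of the density of $\bar U$ over $I$, possibly with additional energy from the singular part. By monotonicity and concavity, $|I|s(U_I)\ge\int_Is(\bar U)\,d\xi>-\infty$. In particular $s$ is continuous at $U_I$. Now (14) gives $H\le\alpha^5/(2C)$, contrary to (15).

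We turn to the proof of (15). Take a smooth $\chi\ge0$ supported in $(T_1,T_2)$, with integral one, and define

$$g(\xi,\lambda)=\int\chi(t)\,[q_\lambda(F)-J-\xi\eta_\lambda](t,\xi t)\,dt .$$

Its dependence on $\lambda$ is known up to an affine function:

$$g=\Phi(\lambda)-\xi\psi(\lambda)+A(\xi)\cdot\lambda+A_0(\xi).\tag{16}$$

The conservation law for $\eta_\lambda$ gives $\partial_\xi g=\int t\chi'(t)\eta_\lambda(t,\xi t)\,dt$. Hence, by (5),

$$|g|+|\partial_\xi g|\le C\bar\eta_\lambda\quad\text{for all }\lambda.\tag{17}$$

Convolve $g$, $\bar U$ and $\bar\sigma$ in $\xi$ with a narrow, smooth, even probability kernel. This preserves (14), (16) and (17). As the kernel shrinks, the upper limit of the new $H$ does not exceed the old one. In case (b) this follows from weak convergence. In case (a) it follows from Fatou's lemma, since $s(U)\le\beta e+C_\beta$ for every $\beta>0$ makes the positive parts uniformly integrable.

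We may thus assume these functions smooth. With $\lambda_\xi=\lambda(\bar U(\xi))$, both cases satisfy

$$D(\lambda_\xi|\lambda)\le\bar\eta_\lambda\le h+D(\lambda_\xi|\lambda).\tag{18}$$

At $\xi=2v$ the function $g$ vanishes together with its gradient at $\lambda_R$. At $\xi=-2v$ it does so at $\lambda_L$. By (14) and (17), $|g|\le C(\varepsilon^2+|\lambda-\lambda^\circ|^2)$ for all $\xi$ and all $\lambda$ near $\lambda^\circ$. By (11),

$$g(\xi,\lambda^\circ)=O(\varepsilon^2),\qquad\nabla g(\xi,\lambda^\circ)=O(\varepsilon).\tag{19}$$

In particular $A$ and $A_0$ are bounded.

Next we exclude thin, extremely hot or cold layers. We claim that, for some $c_1\in(0,c)$,

$$\bar\eta_{\lambda^\circ}\le C(1+h)\qquad(\xi\ge c_1).\tag{20}$$

In case (b) this is (12). In case (a) take $c_\infty<c'<c_1<c$. Since $|pV'(r)|\le c'(p^2/2+V(r))+C$, we have $|F_3|\le c'U_3+C$.

Choose a smooth $\tilde\chi\ge0$ supported in $(0,1/(4v))$ and equal to one on $[T_1,T_2]$. By energy conservation, $\int\tilde\chi\,(\xi U_3-F_3)(t,\xi t)\,dt$ has bounded variation in $\xi$, and so is bounded. Its integrand is at least $\tilde\chi\,[(\xi-c')U_3-C]$. Thus the energy, and with it $\bar U$, is bounded for $\xi\ge c_1$.

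To bound the entropy, note that $\Phi$ is homogeneous of degree one. Therefore (16) gives

$$2g(\xi,\lambda/2)-g(\xi,\lambda)=A_0-\xi\,[s(U_\lambda)+2D(\lambda|\lambda/2)].$$

The function $G=\lambda\cdot w-\min\lambda\cdot w$ is convex in $(r,p)$. Dilation about its minimum gives $\int\exp(-G/2)\le4\int\exp(-G)$, whence $D(\lambda|\lambda/2)\le\ln4$. Taking $\lambda=\lambda_\xi$ and using (17) and (18), we get $|s(\bar U)|\le C(1+h)$. This proves (20).

As a consequence, for $\xi\ge c_1$ and $\lambda$ near $\lambda^\circ$,

$$\partial_\xi g(\xi,\lambda)\le Ch.\tag{21}$$

If $h\ge1$, this follows from (12), (17) and (20). If $h<1$, then (18) and (20) confine $\lambda_\xi$ to a fixed compact set, and (11) applies to $-\partial_\xi g$ at $\lambda_\xi$. This function is $\psi$ plus an affine function, so it is uniformly convex on compact sets. It is therefore at least

$$-Ch-C\sqrt h\,|\lambda-\lambda_\xi|+|\lambda-\lambda_\xi|^2/C\ge-C'h .$$

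## Passage through the speed of sound.

By (11), (17) and (18), $g(\xi,\cdot)$ has an approximate double zero wherever $h$ is small. Near $\xi=c$ it reduces to a function resembling a cubic. Ahead of the shock the double zero is the local maximum of this cubic, and behind the shock it is the local minimum. We estimate the cost of passing from one to the other. Comparison with the two states adjacent to a shock is familiar from the relative entropy theory of conservation laws /17, 19/.

We may assume $H\le\alpha^5$. Note that $\alpha\le C\varepsilon$ is small.

At $\lambda^\circ$, the eigenvalues of $\nabla^2\Phi$ relative to $\nabla^2\psi$ are the characteristic speeds $c,0,-c$. Let $n$ be the eigenvector for $c$, normalized by $\nabla^2\psi[n,n]=1$. Along $n$ one has $ds=0$, $du=-c\,d\tau$ and $dP=-c^2d\tau$. The number

$$\gamma=(\nabla^3\Phi-c\nabla^3\psi)[n,n,n]$$

is the derivative of the speed of sound along $n$, so it is nonzero. Choose the sign of $n$ so that $\gamma>0$.

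Write $\lambda=\lambda^\circ+yn+m$, with $m$ in the span of the other two eigenvectors. The form $dP+c\,du$ vanishes on that span. Hence the coordinate difference $y_L-y_R$ is, up to $O(\varepsilon^2)$, a fixed positive multiple of

$$-\operatorname{sgn}(W_{\tau\tau\tau})\,[P_L-P_R+c(u_L-u_R)].$$

The reflection $x\to-x$, $u\to-u$ preserves the limit equations and regularity. It preserves $u_L-u_R$ and changes the sign of $P_L-P_R$. So we may assume that the last expression equals $\alpha$.

Consider a small box $|y|,|m|\le\rho$, and let $|\xi-c|\le\kappa$, with $\kappa<c-c_1$ small. In the box $g$ is uniformly concave in $m$. By (19), its gradient in $m$ at $m=0$ is $O(\varepsilon+y^2)$. Therefore

$$\Gamma(\xi,y)=\max_m g(\xi,\lambda^\circ+yn+m)$$

is attained at an interior point $m(\xi,y)$, with $m_y=O(\varepsilon+|y|)$. Primes will now denote derivatives in $y$. Differentiation gives $\Gamma'''=\nabla^3g[n+m_y,n+m_y,n+m_y]$. For small $\rho,\kappa,\varepsilon$ we obtain

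$$\gamma/2\le\Gamma'''\le2\gamma,\quad\Gamma(\xi,0)=O(\varepsilon^2),\quad\Gamma'(\xi,0)=O(\varepsilon),\quad\Gamma''(\xi,0)=c-\xi+O(\varepsilon).\tag{22}$$

Fix $\rho$. We check that $\lambda_\xi$ lies in the box whenever $h$ is below a small constant $h_*$. By (20), it lies in a fixed compact set. By (11), (16) and (19), the function

$$q_\lambda(F_{\lambda^\circ})-cD(\lambda^\circ|\lambda)$$

and its gradient are $O(\sqrt h+\varepsilon+\kappa)$ at $\lambda_\xi$. The double zeros of this function are exactly the solutions of (13), so $\lambda^\circ$ is the only one. Compactness proves the assertion for small $h_*,\kappa,\varepsilon$. We now fix $h_*$ and $\kappa$.

Let $y_\xi$ be the coordinate of $\lambda_\xi$ if $h\le h_*$, and let $y_\xi=0$ otherwise. Then

$$|\Gamma(\xi,y_\xi)|+\Gamma'(\xi,y_\xi)^2\le Ch,\qquad|\partial_\xi\Gamma(\xi,y)|\le C(h+|y-y_\xi|^2).\tag{23}$$

For $h\le h_*$ this follows from (11), (17) and (18), because the maximizer at $y_\xi$ lies within $C\sqrt h$ of $\lambda_\xi$. For $h>h_*$ it follows from (20) and the boundedness of $\Gamma$ and $\Gamma'$.

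By (14) and Chebyshev's inequality, choose points

$$\xi_-\in[c-\kappa,c-\kappa/2],\qquad\xi_+\in[c+\kappa/2,c+\kappa]$$

at which $h\le CH$ and $\bar\eta_{\lambda^\circ}\le C\varepsilon^2$. Then $\lambda_{\xi_\pm}=\lambda^\circ+O(\varepsilon)$. Put $y_M=y_{\xi_-}$.

*The amplitude behind the shock.* The function $\varphi=g+(c-\xi)\partial_\xi g$ equals $\Phi-c\psi$ plus an affine function. Its Hessian at $\lambda^\circ$ annihilates $n$. If $\bar\eta_{\lambda^\circ}$ is small, (11) and Taylor's formula give

$$|n\cdot\nabla\varphi(\lambda^\circ)|\le C(\sqrt h+|\lambda_\xi-\lambda^\circ|^2)\le C'(\sqrt h+\bar\eta_{\lambda^\circ}).$$

If $\bar\eta_{\lambda^\circ}$ is not small, the final bound holds by (12) and (17). Thus it holds for all $\xi$.

For $z=n\cdot\nabla g(\xi,\lambda^\circ)$ we have

$$\frac d{d\xi}\,\frac z{c-\xi}=\frac{n\cdot\nabla\varphi(\lambda^\circ)}{(c-\xi)^2}.$$

At $\xi=-2v$ the ratio $z/(c-\xi)$ equals $-y_L+O(\varepsilon^2)$. At $\xi_-$ it equals $-y_M+O(\varepsilon^2+\sqrt H)$. Integration with (14) gives $y_M=y_L+O(\varepsilon^2+\sqrt H)$. If the constant in the hypothesis $\alpha\ge C\varepsilon^2$ is large enough, it follows that

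$$y_M-y_R\ge\alpha/C.\tag{24}$$

Integrating (21) from $\xi$ to $2v$, and from $\xi_-$ to $\xi$, we also get

$$\Gamma(\xi,y_R)\ge-CH,\qquad\Gamma(\xi,y_M)\le CH\qquad(\xi_-\le\xi\le\xi_+).\tag{25}$$

*The cost of the passage.* Define the Lipschitz functions

$$M_1(\xi)=\max_{-\rho\le y\le y_M}\Gamma,\qquad M_2(\xi)=\max_{y_R\le y\le\rho}(-\Gamma).$$

By taking a third difference and using (22), the oscillation of $\Gamma$ on any interval of length $\ell$ is at least $\ell^3/C$. So (24) gives $M_1+M_2\ge\alpha^3/C$.

At $\xi_+$, $\Gamma$ is uniformly concave on $[-\rho,C\varepsilon]$. By (23), $M_1(\xi_+)\le CH$. In the same way, convexity on $[-C\varepsilon,\rho]$ gives $M_2(\xi_-)\le CH$. Since $H\ll\alpha^3$, there is a point $\xi_*\in(\xi_-,\xi_+)$ with

$$M_1(\xi_*)=M_2(\xi_*)=\delta^3,\qquad\delta\ge\alpha/C .$$

The number $\delta$ is small. If $\Gamma''(\xi_*,0)\ge0$, then (22) gives $\Gamma\ge-C\varepsilon^2-C\varepsilon y+\gamma y^3/12$ for $y\ge0$. Also $\Gamma=O(\varepsilon^2)$ for $|y|\le C\varepsilon$, so $M_2\le C\varepsilon^{3/2}$. If $\Gamma''(\xi_*,0)\le0$, the same bound holds for $M_1$.

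Move to the right from $\xi_*$ until $M_1$ or $M_2$ first leaves the interval $(\delta^3/2,2\delta^3)$. This happens before $\xi_+$. For any $\xi$ on the way, let $y_1$ and $y_2$ be points where the two maxima are attained.

By (25), $y_1<y_M$ and $y_2>y_R$. Hence $\Gamma'\le0$ at both points. Since $\Gamma'$ is convex, $\Gamma$ is nonincreasing between them, and so $y_1<y_2$. Its oscillation there is at most $4\delta^3$, which gives $y_2-y_1\le C\delta$.

Both points are therefore $O(\varepsilon+\delta)$ and lie inside $(-\rho,\rho)$. So they are critical points, and

$$\Gamma'(y)=\vartheta(y)(y-y_1)(y-y_2),\qquad\gamma/4\le\vartheta\le\gamma .$$

Since $\Gamma(y_1)-\Gamma(y_2)\ge\delta^3$, we also have $y_2-y_1\ge\delta/C$.

Within a small multiple of $\delta$ from $y_1$ or $y_2$ one has $|\Gamma|\ge\delta^3/4$. Elsewhere $|\Gamma'|\ge\delta^2/C$. Together with integration of $\Gamma'$, this gives, for all $|y|\le\rho$ and $j=1,2$,

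$$|\Gamma(y)|+\Gamma'(y)^2\ge\delta^4/C,\qquad|y-y_j|^3\le C(\delta^3+|\Gamma(y)|).$$

Put $y=y_\xi$ and use (23). We find $h\ge\delta^4/C$, and then

$$|y_\xi-y_j|^2\le C(\delta^2+h^{2/3})\le C'h/\delta^2 .$$

The second inequality in (23) now gives $|dM_j/d\xi|\le Ch/\delta^2$ almost everywhere on the way. One of the $M_j$ changes by at least $\delta^3/2$. Therefore $\delta^3\le CH/\delta^2$, and

$$H\ge\delta^5/C\ge\alpha^5/C'.$$

This proves (15), and with it Theorem 2.

## On irreversibility.

Theorem 2(a) establishes, for these chains, the growth of entropy expected in /1/, and it does so for individual trajectories. Its constant does not depend on the partition, so the growth survives when the cells are refined after $N\to\infty$. Theorem 2(b) shows that the quasi-local distribution cannot follow the motion, even up to a relative entropy $o(N)$, whatever continuous pattern of $x/t$ is assigned to it.

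The proof does not decide whether the chain thermalizes. If local equilibrium fails, the entropy of the fields exceeds the conserved entropy $\sigma$. If $h$ vanished everywhere, the chain would obey Euler's equations with no entropy flux, and the last section shows that no such function of $x/t$ fits the initial step. The nonlinearity of the equation of state thus does the work usually assigned to ergodicity.

The results have the following limits:

- They concern one-dimensional chains with bounded $V''$, and Theorem 2 concerns weak steps.
- The fields $\sigma$ and $J$ may depend on the subsequence.
- Hydrodynamics predicts the rate $\alpha^3$, whereas only $\alpha^5$ has been proved.
- A temperature step at equal pressure and velocity has $\alpha=0$ and is not covered.
- The time average has not been removed, although its window may be arbitrarily short. If the limiting fields depend only on $x/t$, as hydrodynamics predicts, it changes nothing.
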